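\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Gm{\mathbb G_m}
\def\Fq{\mathbb F_q}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\O{\mathcal O}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\J{\mathcal J}
\def\K{\mathcal K}
\def\L{\mathcal L}
\def\M{\mathcal M}
\def\eps{\varepsilon}
\def\Sym{{\rm Sym}}
\def\Conf{{\rm PConf}}
\def\ord{{\rm ord}}

\begin{document}

\title[Sheaves of roots and prime pairs]{Sheaves of roots and square-root cancellation for prime pairs over $\Fq[T]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

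\begin{abstract}
We prove the Hardy--Littlewood formula for prime pairs $f,f+h$ in $\Fq[T]$ with error term $X^{1/2+\eps}$, where $X=q^{\deg f}$ and $\Fq$ is any fixed field whose characteristic is large in terms of $\eps$. This holds for every fixed shift $h$ and, in the Goldbach range $\deg h=\deg f$, for every squarefree $h$. We obtain the same error term for primes of the form $f^r+h$, for prime tuples with proportional shifts, and for the corresponding Chowla sums. These results come from a vanishing theorem for exterior powers of the sheaf of roots on the space of binary forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be the space of binary forms of degree $n$. Every representation $\rho$ of $S_n$ defines a local system on the forms with distinct roots, and hence a perverse sheaf ${\bf L}_\rho$ on $V$. Dobrovolska \cite{Do} found the Fourier--Deligne transform of ${\bf L}_\rho$ for Young diagrams with a long first row, and used tensor products and convolutions to study Kronecker coefficients.

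Over a finite field these sheaves describe the factorization of polynomials. Let $\rho$ be the $m$-th exterior power of the permutation representation. Away from the origin, ${\bf L}_\rho$ is a shift of $\wedge^m\F$, where $\F$ is the sheaf of functions on the set of roots. Up to sign, its trace function is $\sum_{D\mid f,\ \deg D=m}\mu(D)$. The von Mangoldt function $\Lambda$ and the M\"obius function $\mu$ are linear combinations of such sums. Thus the twin prime and Goldbach problems concern the stalks of convolutions ${\bf L}_\rho*{\bf L}_{\rho'}$. Long first rows correspond to short divisors $D$, for which the sums are elementary. In this paper we treat all $m$, with the error exponent that is expected to be best possible.

The main results are Theorem \ref{pairs} and its generalization, Theorem \ref{general}. Their geometric source is Theorem \ref{vanishing}.

\subsection*{Main theorem for pairs}
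Let $q$ be a power of a prime $p$, and let $\M_n$ be the set of monic polynomials of degree $n$ in $\Fq[T]$. Primes $P$ and divisors $D$ are monic, and $|P|=q^{\deg P}$. The functions $\Lambda$ and $\mu$ are invariant under $\Fq^\times$ and vanish at $0$. For $h\neq0$ put
$$\mathfrak S(h)=\prod_{P\mid h}\Big(1-\frac1{|P|}\Big)^{-1}\prod_{P\nmid h}\Big(1-\frac1{(|P|-1)^2}\Big).$$

\begin{theorem}\label{pairs}
For every $\eps>0$ there are $p_0$ and $n_0$ with the following property. Let $p\ge p_0$, $n\ge n_0$, and let $h\ne0$ have degree at most $n$. If $h$ has $w$ distinct multiple roots in $\overline{\mathbb F}_q$, then
$$\Big|\sum_{f\in\M_n}\Lambda(f)\Lambda(f+h)-\mathfrak S(h)q^n\Big|\le q^{(\frac12+\eps)n+\frac w2}.$$
\end{theorem}

For fixed $h$ the error is therefore $O(X^{1/2+\eps})$, with $X=q^n$. The case $\deg h=n$ is the Goldbach problem. There the error is at most $X^{1/2+\eps}$ for every squarefree $h$, and at most $X^{3/4+\eps}$ for every $h$. Prime fields are allowed.

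\subsection*{Main theorem for several factors}
Let $1\le r\le d$. Let $B_1,\dots,B_k$ be disjoint nonempty subsets of $\overline{\mathbb F}_q$, each stable under Frobenius and under multiplication by $r$-th roots of unity. Put $d_j=|B_j|$ and $B=\bigcup B_j$, and assume $|B|=d$. For $0\ne h\in\Fq[T]$ define polynomials over $\Fq[T]$ by
$$F_j(Y)=\prod_{x\in B_j}(Y-xh^{1/r}),\qquad F=F_1\cdots F_k.$$
Let $w$ be the number of distinct roots of $h$ whose multiplicity is not $r$. Let $\varrho(P)$ be the number of roots of $F$ in $\Fq[T]/P$. The Bateman--Horn constant is $\mathfrak S=\prod_P(1-\varrho(P)/|P|)(1-1/|P|)^{-k}$, the product being ordered by degree.

\begin{theorem}\label{general}
There are $p_0$ and $n_0$, depending only on $d$ and $\eps>0$, such that the following holds for $p\ge p_0$ and $n\ge n_0$.

{\rm (a)} If $\deg h\le rn$ and each $F_j$ is irreducible over $\Fq(T)$, then
$$\Big|\sum_{f\in\M_n}\prod_{j=1}^k\Lambda(F_j(f))-\mathfrak S\,q^n\Big|\le q^{(\frac12+\eps)n+\frac w2}.$$

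{\rm (b)} If $\deg h<rn$, each $\alpha_j$ is $\Lambda$ or $\mu$, and at least one is $\mu$, then
$$\Big|\sum_{f\in\M_n}\prod_{j=1}^k\alpha_j(F_j(f))\Big|\le q^{(\frac12+\eps)n+\frac w2}.$$
\end{theorem}

\begin{example}
For $r=1$ and $|B_j|=1$ we get the tuples $f+c_1h,\dots,f+c_kh$ with distinct $c_j\in\Fq$. This includes Theorem \ref{pairs}, the Chowla sums $\sum\prod_j\mu(f+c_jh)$, and the sum of $\mu$ over shifted primes. For $B=\{x:x^r=-1\}$ we get $f^r+h$, and $r=2$ is Landau's problem.
\end{example}

\begin{remark}
We do not compute $p_0$. Triples $f,f+h_1,f+h_2$ with $h_1/h_2$ nonconstant are not covered, because Lemma \ref{normalform} uses the special shape of $F$. We expect that the term $w/2$ can be removed, but do not prove this.
\end{remark}

\subsection*{Relation with earlier results}
For fixed $n$ and $q\to\infty$, see \cite{BS}, \cite{CR}, \cite{En}. For fixed $q$, Sawin and Shusterman proved the twin prime, Chowla and quadratic Bateman--Horn conjectures with a small power saving when $q$ is a large enough power of an odd prime \cite{SS1}, \cite{SS2}. The closest result is that of Gou, Wang and Xu \cite{GWX}. For every odd $q>10^{200}$ they prove the prime pair and Goldbach formulas with error $O(X^{23/24})$. Over $\mathbb Z$ they derive the error $X^{1/2+\eps}$ for prime pairs from the Riemann hypothesis and the ratios conjecture with square-root error. Near square-root cancellation for one factorization function in an interval or a squarefree progression is due to Sawin \cite{S1}, \cite{S2}, whose use of vanishing cycles is a model for ours.

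Our proof has three steps. The first is a vanishing theorem over $\C$ for Laurent polynomials of degree $e$. We retract onto the functions whose critical values lie on a line, as is done for polynomials in \cite{DM}. There the roots can be numbered continuously. A Koszul complex then propagates the vanishing from short divisors to all divisors, as for linear strands of syzygies \cite{Gr}.

The second step passes to a fixed characteristic and unbounded degree. A form of degree $n$ cannot vanish to order $E$ at more than $n/E$ points. The resulting open cover lets us use the first step only for $e<E$. This is a geometric analog of Anick's bound \cite{An} for algebras without relations of low degree, under the dictionary of \cite{KS}. Vanishing lines for braid group homology are also deduced from finitely many cases in \cite{Ma}.

The outcome is that the normalized sum hardly changes when $h$ is replaced by $hQ^r$, for a prime $Q$ of degree about $n/E$. (Correlations at $h$ and at prime multiples of $h$ are also compared in \cite{T}, by other means.) The third step repeats this replacement until all the divisors are short compared with $f$.

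\subsection*{Organization of the paper}
Section 2 collects facts about nearby cycles. Section 3 treats Laurent polynomials and Section 4 treats binary forms. In Section 5 we prove Theorem \ref{general}.

\section{Perverse degrees and nearby cycles}

The references for this section are \cite{BBD} and \cite{I}. We use constructible $\Ql$-sheaves with $\ell=2$, in characteristic different from $2$. Over $\C$ we also use the classical topology. A complex $\G$ has \emph{perverse degree} $\le a$ if $\dim{\rm supp}\,\mathcal H^i\G\le a-i$ for all $i$. We need the following standard facts.

\begin{enumerate}
\item[(P1)] (Artin.) If $\G$ has perverse degree $\le a$ on a union of $c$ affine open sets, its cohomology vanishes in degrees $>a+c-1$.
\item[(P2)] The $!$-restriction to a subvariety cut out by $c$ equations raises the perverse degree by at most $c$.
\item[(P3)] Let $t$ be a function on a variety, let $\jmath$ and $\iota$ be the inclusions of $\{t\ne0\}$ and $\{t=0\}$, and let $\G$ be a complex on $\{t\ne0\}$. If $\G$ has perverse degree $\le a$ on the geometric generic fiber, then so does the complex of nearby cycles $\Psi\G$. We have $\iota^!\jmath_!\G=R\Gamma(I,\Psi\G)[-1]$, where the inertia group $I$ has cohomological dimension $1$. This formula commutes with $!$-restriction to subvarieties of $\{t=0\}$.
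\item[(P4)] (Gabber, \cite{I}, Theorem 4.7.) For fiber products over the $t$-line, $\Psi(\G_1\boxtimes\G_2)=\Psi\G_1\boxtimes\Psi\G_2$.
\item[(P5)] (See \cite{Br}, Lemma 6.) If $\Gm$ acts on an affine space with positive weights and $\G$ is equivariant, then the costalk of $\G$ at the origin is $R\Gamma_c(\G)$.
\end{enumerate}

Let $\J$ be the derived direct image of $\Ql$ under $\Gm\to\A^1$. Then $\mathcal H^0\J=\Ql$, the sheaf $\mathcal H^1\J$ is $\Ql(-1)$ at the origin, and $R\Gamma_c(\A^1,\J)=0$. We write $\J(g)$ for its pullback by a function $g$. This does not change when $g$ is multiplied by a unit. Similarly $\L_\chi(g)$ is the Kummer sheaf, extended by zero, and $\L_\psi(g)$ is the Artin--Schreier sheaf.

For a quasi-finite map $\pi:Z\to Y$ we call $\F=\pi_!\Ql$ the \emph{sheaf of functions on the fibers}. Then $\wedge^m\F$ is the sign part of the direct image with compact supports from the variety of $m$-tuples of distinct points of a fiber. We put $\wedge^\bullet\F=\bigoplus_m\wedge^m\F$, in degree $0$.

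\begin{lemma}\label{costalk}
Let $\Gm$ act on $\A^e\times\A^1$ over $\overline{\mathbb F}_p$ with positive weights on the coordinates, the last of which is $t$. Let $\G$ be an equivariant complex on $\A^e\times\Gm$, defined over a finite field. If $H^i_c(\A^e,\G|_{t=1})=0$ for $i>a$, then the costalk of $\Psi\G$ at the origin vanishes in degrees $>a$.
\end{lemma}

\begin{proof}
Let $H$ be the top nonzero cohomology group of the costalk, in degree $b$. We first use Verdier's argument (see \cite{K1}, 4.1.6). By equivariance, the representation $H$ of $I$ is isomorphic to its pullbacks by all dilations of $t$. Since $\overline{\mathbb F}_p^{\,\times}$ is divisible, the same holds for each irreducible constituent. For $N$ prime to $p$, such a constituent extends to the inertia group of $\overline{\mathbb F}_p((t^N))$, so its Swan conductor is divisible by $N$. Hence it is a tame character. It has finite order by the local monodromy theorem.

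So there is a Kummer sheaf $\L$ on $\Gm$ with $H^1(I,H\otimes\L)\ne0$. By (P3), the costalk of $\jmath_!(\G\otimes\L)$ at the origin is nonzero in degree $b+2$. This complex is equivariant for a power of the action, so (P5) gives $H_c^{b+2}(\A^e\times\Gm,\G\otimes\L)\ne0$. All the fibers over $\Gm$ are isomorphic, and the Leray spectral sequence gives $b\le a$.
\end{proof}

\section{Vanishing for Laurent polynomials}

Let $e\ge2$, and let $B$ be a set of $d$ elements of an algebraically closed field. Let $M\cong\A^e$ be the space of Laurent polynomials
$$\phi=f/z,\qquad f=z^e+c_{e-1}z^{e-1}+\dots+c_0.$$
Let $\F$ be the sheaf on $M$ of functions on the sets $\{z\ne0:\phi(z)\in B\}$.

\begin{proposition}\label{local}
There is a nondecreasing sequence of positive integers $\delta_e=o(e)$, depending only on $d$, with the following property. If the characteristic is zero or is large in terms of $d$ and $e$, then for every $B$
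$$H^i_c(M,\wedge^\bullet\F\otimes\J(c_0))=0\qquad\text{for } i>e+\delta_e.$$
\end{proposition}

Until the end of the proof we work over $\C$. We write $\Conf_m$ for the space of ordered $m$-tuples of distinct points.

\begin{lemma}\label{config}
There is a nondecreasing sequence of nonnegative integers $\eta_e=o(e)$, depending only on $d$, such that for $m\le e$ and $j<m-\eta_e$ the sign representation of $S_m$ does not occur in $H^j(\Conf_m(\C^\times)\times B^m)$.
\end{lemma}

\begin{proof}
The space $\Conf_m(\C^\times)$ is homotopy equivalent to $\Conf_{m+1}(\C)$. Its cohomology is equivariantly a direct sum over the set partitions of $\{0,\dots,m\}$, in which a block of size $b$ contributes the tensor factor $H^{b-1}(\Conf_b(\C))$; see \cite{LS}. A partition with $\beta$ blocks not containing $0$ contributes in degree $m-\beta$.

Let $U_b$ be the sign part of $H^{b-1}(\Conf_b(\C)\times B^b)$. Exchanging two blocks of size $b$ gives the Koszul sign $(-1)^{b-1}$, and is a permutation of sign $(-1)^b$. Hence $\beta_b$ blocks of size $b$ contribute $\wedge^{\beta_b}U_b$ to the sign part. So $\beta_b\le\dim U_b$, and $\beta\le\sum_{b\le L}\dim U_b+e/L$ for every $L\ge1$. Let $\eta_e$ be the minimum of this bound over $L$, rounded up.
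\end{proof}

We use the following affine subspaces of $M$, which we call \emph{models}. For $x\in B$ and $-1\le l\le e-1$ put
$$M^x_l=\{\phi=x+z^lg:\ g\text{ monic of degree }N=e-1-l\}.$$
This space has dimension $N$. We have $M^x_{-1}=M$ and $M_0^x=\{c_0=0\}$. On $M^x_l$ define monic polynomials $g_y$ for $y\in B$ by $g_x=g$ and $g_y=z^{\max(0,-l)}(\phi-y)$ for $y\ne x$. Let $\F'$ be the direct sum over $y$ of the sheaves of functions on the roots of $g_y$. It contains the restriction of $\F$.

\begin{lemma}\label{duality}
For a model $M'$ of dimension $N$, the group $H_c^{2N-j}(M',\wedge^m\F')$ is dual to $H^j(M',\wedge^m\F')$.
\end{lemma}

\begin{proof}
Let $X'\to M'$ be the finite cover that orders the roots of every $g_y$, and let $G=\prod_yS_{\deg g_y}$. For a Young subgroup, the invariants in an exterior power of the permutation representation are the exterior power of the invariants. Hence the cohomology of $\wedge^m\F'$ is $(H^*(X')\otimes\wedge^m{\rm perm})^G$, with or without compact supports. By Poincar\'e duality it suffices to show that $X'$ is smooth.

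Put $\gamma_y=\gcd(g_y,g_y')$. The differential of the map from ordered roots to monic polynomials has as its image the multiples of $\gamma_y$. So we must show that the variations of $g$ surject onto $\bigoplus_y\C[z]/(\gamma_y)$. The $\gamma_y$ are pairwise coprime and divide $lg+zg'$, which has degree $N$. The variation of $g$ is an arbitrary polynomial of degree $<N$. The variation of $g_y$ is its product with a unit modulo $\gamma_y$. The Chinese remainder theorem finishes the proof.
\end{proof}

\begin{lemma}\label{retract}
There is a closed subset $A\subset M$ such that:

{\rm (a)} $H^*(M',\wedge^m\F)\to H^*(A\cap M',\wedge^m\F)$ is an isomorphism for every model $M'$;

{\rm (b)} $\F|_A$ is a subsheaf of a constant sheaf of finite rank.
\end{lemma}

\begin{proof}
Let $\lambda:M\to\Sym^e\C$ be the Lyashko--Looijenga map. It sends $\phi$ to the values of $f'$ at the $e$ roots of $zf'-f$. If $c_0\ne0$, these are the critical values of $\phi$. If $c_0=0$, they are the critical values of the polynomial $\phi$ together with $\phi(0)$ taken twice. Suppose they all vanish. Then every root of $zf'-f$ is a multiple root of $f$, and counting multiplicities gives $f=z^e$. Since $\lambda$ is weighted homogeneous, it is finite.

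Rescaling $z$ rotates $B$, so we may assume that the points of $B$ have distinct real parts. Then $B$ lies on the graph $\Omega\subset\C$ of a piecewise linear function $\mathbb R\to\mathbb R$ with compact support. Put $A=\lambda^{-1}(\Sym^e\Omega)$. For $0\le\tau\le1$ let $\theta_\tau:\C\to\C$ multiply the vertical displacement from $\Omega$ by $1-\tau$.

(a) For $\tau<1$ the map $\theta_\tau$ is a quasiconformal homeomorphism fixing $B$. By uniformization, $\theta_\tau\circ\phi=\phi_\tau\circ\psi_\tau$ for a unique continuous family of $\phi_\tau\in M$ and homeomorphisms $\psi_\tau$ of $\C$ fixing $0$, with $\psi_0={\rm id}$. This construction can be run backwards. So the paths $\phi_\tau$ starting in a fiber $\lambda^{-1}(P)$ are disjoint and exhaust the fibers over $\theta_\tau(P)$. Each path lies in $M'$ or is disjoint from it, and $\F$ is constant along it. Hence $\G=\lambda_*(\wedge^m\F|_{M'})$ is constant along each path $\theta_\tau(P)$, $0\le\tau<1$.

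Let $\Theta:\Sym^e\C\times[0,1]\to\Sym^e\C$ be the induced homotopy. By proper base change, restriction to $\tau=1$ is an isomorphism on $H^*(\Theta^*\G)$. We obtain maps
$$H^*(\Sym^e\Omega,\G)\to H^*(\Sym^e\C,\Theta_1^*\G)\cong H^*(\Sym^e\C\times[0,1],\Theta^*\G)\to H^*(\Sym^e\C,\G),$$
the last being restriction to $\tau=0$. Their composition is inverse to the restriction map, because $\Theta_0$ is the identity and $\Theta$ fixes $\Sym^e\Omega$ pointwise.

(b) Let $y\in B$, $\phi\in A$ and $v>0$. The number $u=y+v\sqrt{-1}$ is not in $\Omega$, so $f-uz$ has $e$ distinct roots. As $v\to\infty$, one root tends to $0$ and the others are asymptotic to the $(e-1)$-th roots of $v\sqrt{-1}$, locally uniformly in $\phi$. This numbers the roots continuously on $A\times(0,\infty)$.

The numbering extends continuously to $v=0$. Indeed, choose small disjoint discs about the roots of $f-yz$ for a given $\phi$. For nearby $\phi$ and $0\le v\le v_0$ all the roots lie in these discs, so each numbered root stays in the disc that contains it at $v=v_0$. Thus $f-yz=\prod_i(z-\zeta_{y,i}(\phi))$ with continuous functions $\zeta_{y,i}$ on $A$. Evaluation at the $\zeta_{y,i}$ embeds $\F|_A$ in $\Ql^{\,de}$.
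\end{proof}

\begin{definition}
Let $\G$ be $\F$ or $\F'$. Property $C_\eta(\G)$ says that $H_c^{2N-j}(M',\wedge^m\G)=0$ for all models $M'$, all $m$, and $j<\min(m,N)-\eta$, where $N=\dim M'$. Property $O_\eta(\G)$ says the same of $H^j(M',\wedge^m\G)$. The \emph{short form} of either property is its restriction to $m\le N$.
\end{definition}

\begin{lemma}\label{transfer}
Either of $C_\eta(\F)$, $O_\eta(\F)$ implies the other with $\eta+2d$ in place of $\eta$. The same holds for the short forms.
\end{lemma}

\begin{proof}
On $M^x_l$ the quotient $\F'/\F$ is the sum over $y$ of the constant sheaves on the loci $g_y(0)=0$. For $l=-1$ all these loci equal $M_0^x$. For $l=0$ they are the disjoint models $M_1^y$. For $l\ge1$ only $M^x_{l+1}$ can occur. Hence $\mathcal Q=\wedge^m\F'/\wedge^m\F$ is an iterated extension of sheaves $\wedge^{m-i}\F$ on models of dimension $N-1$. Here $1\le i\le d$, and $i=1$ if $l\ge0$.

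Since $\min(m-i,N-1)\ge\min(m,N)-d$, either property for $\F$ implies the same property for $\F'$ with $\eta+d$.

In the other direction the relevant groups are $H^{j-1}(\mathcal Q)$ and $H_c^{2(N-1)-(j-1)}(\mathcal Q)$. For $l\ge0$ the numbers $j$, $m$ and $N$ all drop by one. So induction on $N$ deduces either property for $\F$ from the same property for $\F'$, with no change in $\eta$. The last step, $l=-1$, adds at most $d$.

Finally, $C_\eta(\F')$ and $O_\eta(\F')$ are equivalent by Lemma \ref{duality}. All these steps preserve the condition $m\le N$.
\end{proof}

\begin{lemma}\label{koszul}
For $\eta\ge0$, the short form of $O_\eta(\F)$ implies $O_\eta(\F)$.
\end{lemma}

\begin{proof}
By Lemma \ref{retract} we may work on $A\cap M'$, where $\F$ is a subsheaf of a constant sheaf $W$. The Koszul complex
$$0\to\wedge^m\F\to\wedge^{m-1}\F\otimes W\to\dots\to\Sym^mW\to\Sym^m(W/\F)\to0$$
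is exact. Let $m>N$ and $j<N-\eta$. Then $H^j(\wedge^m\F)=0$ provided that $H^{j-i+1}(\wedge^{m-i}\F)=0$ for $1\le i\le j+1$. We have $j-i+1<\min(m-i,N)-\eta$, so this holds by induction on $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $M'$ be a model and $m\le N$. Consider the variety of tuples $(\phi,z_1,\dots,z_m)$ with $\phi\in M'$, the $z_i$ distinct and nonzero, and $\phi(z_i)\in B$. By interpolation it is an affine bundle of rank $N-m$ over $\Conf_m(\C^\times)\times B^m$. Lemma \ref{config} and Poincar\'e duality give the short form of $C_{\eta_e}(\F)$. Applying Lemma \ref{transfer}, Lemma \ref{koszul}, and Lemma \ref{transfer} again, we obtain $C_{\delta_e}(\F)$ with $\delta_e=\eta_e+4d$.

If $m\ge e$, this property for the models $M$ and $\{c_0=0\}$ shows that $H_c^i(M,\wedge^m\F\otimes\J(c_0))=0$ for $i>e+\delta_e$. If $m<e$, the above variety for $M'=M$ is an affine bundle over $\Conf_m(\C^\times)\times B^m\times\A^1$, with last coordinate $c_0$. Then all the groups vanish, because $R\Gamma_c(\A^1,\J)=0$.

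This proves the statement over $\C$ for every $B$. The groups in question are the stalks of constructible sheaves on the scheme $\Conf_d(\A^1)$ over $\mathbb Z[1/2]$. A constructible subset of this scheme with no points of characteristic zero lies over finitely many primes.
\end{proof}

We also need a version with a parameter. On $M\times\Gm$, let $\mathcal C_e$ be the complex $\wedge^\bullet\F\otimes\J(c_0)$ formed with the set $tB$ in place of $B$. It is equivariant when $c_i$ has weight $e-i$ and $t$ has weight $e-1$. By Lemma \ref{costalk}, over $\overline{\mathbb F}_p$ with $p$ large in terms of $d$ and $e$,
\begin{equation}\label{localcostalk}
\text{the costalk of }\Psi\mathcal C_e\text{ at the origin vanishes in degrees}>e+\delta_e.
\end{equation}

\section{Vanishing for binary forms}

We work over $\overline{\mathbb F}_q$ with $p>d+1$, and keep the notation $r,B_j,F_j,h,w$ of the introduction, with $\deg h\le rn$. Identify $V=H^0(\P^1,\O(n))$ with the polynomials of degree $\le n$, and let $f(\infty)$ be the coefficient of $T^n$. We regard $h$ as a section of $\O(rn)$; the number $w$ counts only roots in $\A^1$. Fix the following data:
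\begin{itemize}
\item a finite set $\mathcal P\subset\P^1$ containing $\infty$;
\item a subset $Q\subset\mathcal P-\{\infty\}$ of size $s\le n+1$, at each point of which $h$ has order exactly $r$;
\item subsets $R_1,\dots,R_k$ of $\mathcal P-(Q\cup\{\infty\})$;
\item a Kummer sheaf $\L_\chi$.
\end{itemize}
Let $V^\circ\subset V$ be the locus where $F(f)$ is not the zero polynomial and each $F_j(f)$ vanishes on $R_j$. On $V^\circ$ let $\F_j$ be the sheaf of functions on the roots of $F_j(f)$ outside $\mathcal P$. Define
$$\K=\bigotimes_{j=1}^k\wedge^\bullet\F_j\ \otimes\ \bigotimes_{a\in Q}\J(f(a))\ \otimes\ \L_\chi(f(\infty)),$$
extended by zero to $V$. It has perverse degree $\le n+1$.

\begin{theorem}\label{vanishing}
Let $E\ge2$ and let $p$ be large in terms of $d$ and $E$. If $sE>n$, then
$$H^i_c(V,\K)=0\qquad\text{for }\ i>n+w+s(\delta_E+1)+\frac{3(n+1)}p+3.$$
\end{theorem}

We study $\K$ near the hyperplane at infinity. For $t\ne0$ put $\widetilde\K_{(f,t)}=\K_{f/t}$ and $F_j(f,t)=t^{d_j}F_j(f/t)$. Fix $0\ne f_0\in V$, and let $\O$ be the henselization of $V\times\A^1$ at $(f_0,0)$, with maximal ideal $\mathfrak m$. Let $b$ run over the zeros of $f_0$ in $\P^1$, and let $e_b$ be their multiplicities. Over $\O$, the zero scheme of $F_j(f,t)$ is the disjoint union of finite flat schemes $Z_{b,j}$, one for each $b$.

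If some point of some $R_j$ is not a zero of $f_0$, then $\widetilde\K$ vanishes near $(f_0,0)$. Otherwise
$$\widetilde\K\cong\L_\chi(1/t)\otimes\bigotimes_b\K_b\qquad\text{on }{\rm Spec}\,\O[1/t].$$
Here $\K_b$ is the tensor product over $j$ of the exterior algebras of the sheaves of functions on the fibers of $Z_{b,j}-\mathcal P$. It is further tensored with $\J(f(b))$ if $b\in Q$, with $\L_\chi(f(b))$ if $b=\infty$, and with the constant sheaf on $\{F_j(f,t)(b)=0\}$ if $b\in R_j$.

Call $b$ \emph{fixed} if $b\in\mathcal P$ or $h(b)=0$. Put $\omega=d\log(f_0^r/h)$ and assume $\omega\ne0$. Define $\kappa_b=0$ if $e_b=1$ and $\ord_bh=r$, and $\kappa_b=1+\ord_b\,\omega$ otherwise. Then $\kappa_b\ge0$. Put
$$\nu_b=e_b+\kappa_b\quad\text{if $b$ is fixed},\qquad\nu_b=e_b+\kappa_b-1\quad\text{otherwise}.$$

\begin{lemma}\label{normalform}
There is a tuple $c_b$ of $\nu_b$ elements of $\mathfrak m$ with the following properties.

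{\rm (a)} Their differentials at $(f_0,0)$ span the same space as the first $\nu_b$ Taylor coefficients of $f$ at $b$.

{\rm (b)} $\K_b$ is the pullback by $(c_b,t)$ of a complex on the part $t\ne0$ of an \'etale neighborhood of the origin in $\A^{\nu_b}\times\A^1$. If $b\in Q$, then $f(b)$ is a unit times the first entry of $c_b$.

{\rm (c)} If $b\in Q$ and $e_b<p$, then $\nu_b=e_b$ and the locus $\{t=0,\ c_b=0\}$ is $\{t=0,\ \ord_bf\ge e_b\}$. If moreover $e_b\ge2$, the complex in {\rm (b)} is $\mathcal C_{e_b}$.
\end{lemma}

\begin{proof}
Let $l=\ord_bh$. On the henselization of $\P^1$ at $b$, choose a coordinate $z$ and a trivialization of $\O(n)$ in which $h=z^l$. This is possible because $p\nmid r$. Then $F_j(f,t)=\prod_{x\in B_j}(f-txz^{l/r})$.

Suppose first that $e_b=1$ and $l=r$. Each factor $f-txz$ has one root in $\mathfrak m$, and this root is a unit times $f(b)$. Where $tf(b)\ne0$ these roots are distinct and nonzero, and where $f(b)=0$ they all vanish. So we can take $c_b=f(b)$.

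In the other cases, consider $f$ as an element of $\widehat\O[[z]]$, and let $v\in\mathfrak m\widehat\O[[z]]$. We use the substitutions
$$f(z)\mapsto f(z+v)\quad\text{($b$ not fixed)},\qquad f(z)\mapsto(1+v)^{-l/r}f(z+zv)\quad\text{($b$ fixed)}.$$
They induce isomorphisms of the algebras $\widehat\O[[z]]/(F_j(f,t))$. When $b$ is fixed, they multiply $z$ and $f(b)$ by units. To first order they add to $f$ the series $vf_0'$ and $v(zf_0'-\frac lrf_0)$, respectively. In both cases the factor of $v$ has order exactly $\nu_b$ in $z$. By successive approximation modulo powers of $\mathfrak m$, we can therefore transform $f$ into
\begin{equation}\label{nf}
f_0+\sum_{i<\nu_b}c_{b,i}z^i,\qquad c_{b,i}\in\mathfrak m\widehat\O,
\end{equation}
and the sum is congruent to $f-f_0$ modulo $(\mathfrak m^2,z^{\nu_b})$.

Thus, over $\widehat\O$, the $Z_{b,j}$ are pulled back by $(c_b,t)$ from the finite flat schemes defined by the family \eqref{nf}. For fixed $b$, this identification respects the ideals $(z)$ and $(f(b))$. The choice of $c_b$, of the isomorphisms of finite free algebras, and of the unit multipliers is a problem of finite presentation. By Artin approximation (\cite{Ar}, Theorem 1.12) it has a solution over $\O$ that agrees with the formal one modulo $\mathfrak m^2$. These data determine $\K_b$, which proves (a) and (b).

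Let $b\in Q$ and $2\le e_b<p$. The residue of $\omega$ at $b$ is $r(e_b-1)\ne0$, so $\nu_b=e_b$. We take for $z$ an $(e_b-1)$-th root of $f_0/h^{1/r}$. Then $f_0=z^{e_b}$, and \eqref{nf} is the family defining $\mathcal C_{e_b}$. On $t=0$, each of the two conditions in (c) says that $z$ is nilpotent on the fiber of $Z_{b,1}$.
\end{proof}

\begin{definition}
The form $f_0$ is \emph{good} if $\omega\ne0$ and $\sum_b\nu_b\le n+1$. Let $\Sigma\subset\P(V)$ be the closure of the set of forms that are not good.
\end{definition}

\begin{lemma}\label{bad}
We have $\dim\Sigma\le3(n+1)/p+w+1$.
\end{lemma}

\begin{proof}
Partition $\P(V)$ according to the multiplicities of the zeros at each fixed point and elsewhere. In one part, choose the positions of the non-fixed zeros whose multiplicity is divisible by $p$. This uses at most $n/p$ parameters. Let $z_1,\dots,z_\rho\in\A^1$ be the other non-fixed zeros. We may assume $\rho>0$, so that $\omega\ne0$.

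If $\kappa_b>0$, then $p$ divides $re_b-\ord_bh$. So $e_b\ge p$ unless $\ord_bh\notin\{0,r\}$. Hence the set $W$ of zeros with $\kappa_b>0$ has at most $n/p+w+1$ elements, and it contains no $z_i$. We have $\sum\nu_b\le n-\rho+\sum\kappa_b$. So for a form that is not good there are integers $0\le\kappa'_b\le\kappa_b$, for $b\in W$, with sum $\rho+1$.

For each of the finitely many choices of the $\kappa'_b$, consider the scheme of tuples $(z_i)$ defined by the conditions $\ord_b\,\omega\ge\kappa'_b-1$. A tangent vector $(\dot z_i)$ gives a rational function $g=\sum_ie_{z_i}\dot z_i/(T-z_i)$ with $\ord_b\,dg\ge\kappa_b'-1$, and $g$ determines the vector. Among the first $\kappa'_b$ Taylor coefficients of $g$ at $b$, only the $\lceil\kappa_b'/p\rceil$ coefficients with index divisible by $p$ can be nonzero. If these vanish for all $b$, then $g$ has $\rho+1$ zeros and at most $\rho$ poles, so $g=0$. Thus the tangent space has dimension at most $(\rho+1)/p+|W|$. Adding the $n/p$ parameters gives the bound.
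\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $\jmath$ and $\iota$ be the inclusions of $V$ and of the hyperplane at infinity $\P(V)$ in the projective closure of $V$. Put $\G=\iota^!\jmath_!\K$. There is an exact sequence
$$H^i(\P(V),\G)\to H_c^i(V,\K)\to H^i(V,\K).$$
The last group vanishes for $i>n+1$ by (P1), so it is enough to treat the first.

Let $\sigma=\dim\Sigma$. Choose $\sigma+1$ hyperplanes in $\P(V)$ whose intersection $\Pi$ misses $\Sigma$. By (P2), $\G$ has perverse degree $\le n+2$. By (P1), $H^i(\P(V)-\Pi,\G)=0$ for $i>n+2+\sigma$. It remains to bound the cohomology of the $!$-restriction of $\G$ to $\Pi$.

For $a\in Q$ put $U_a=\{f:\ord_af<E\}$. Since $sE>n$, these $s$ open sets cover $\P(V)$. For a nonempty subset $Q'\subset Q$, the intersection $\bigcap_{a\in Q'}U_a$ is stratified by the sets
$$S=\{f:\ \ord_af=e_a\text{ for }a\in Q'\},\qquad0\le e_a<E.$$
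Each $S$ is the complement of a nonempty union of hyperplanes in a linear subspace, so it is affine. We claim that
\begin{equation}\label{claim}
\iota_S^!\G\text{ has perverse degree}\le n+2+s\delta_E\text{ on }S-\Sigma.
\end{equation}

Let $f_0$ lie over a point of $S-\Sigma$, and assume that $\widetilde\K$ is nonzero near $(f_0,0)$. Since $f_0$ is good, the Chinese remainder theorem shows that the Taylor coefficients in Lemma \ref{normalform}(a), for all $b$ together, are linearly independent. So the $c_b$ and $t$ are part of a system of \'etale coordinates. Write this system as $((c_a)_{a\in Q''},y,t)$, where $Q''=\{a\in Q':e_a>0\}$. The cone $\widetilde S$ over $S$ is locally given by $t=0$ and $c_a=0$ for $a\in Q''$.

By Lemma \ref{normalform}, $\widetilde\K$ is locally an external product over the $t$-line of complexes in the variables $(c_a,t)$ and of a complex $\K'$ in $(y,t)$. The only factors of $\K'$ that are not sheaves are the complexes $\J$ of distinct coordinates. So by (P3), $\Psi\K'$ has perverse degree at most the number of $y$-coordinates, which is $n+1-\sum e_a$.

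The nearby cycles of the factor at $a$ have costalk in degrees $\le e_a+\delta_E$. This is \eqref{localcostalk} if $e_a\ge2$, and follows from (P2) and (P3) if $e_a=1$. By (P4), the $!$-restriction of $\Psi\widetilde\K$ to $\widetilde S$ has perverse degree $\le n+1+s\delta_E$. Passing from $\Psi\widetilde\K$ to $\iota^!\jmath_!\widetilde\K$ adds at most $2$ by (P3), and descending from the cone subtracts $1$. This proves \eqref{claim}.

By (P2) and (P1), the $!$-restriction of $\G$ to $S\cap\Pi$ has no cohomology in degrees above $n+3+s\delta_E+\sigma$. By excision the same holds on each intersection of the sets $U_a\cap\Pi$. The Mayer--Vietoris spectral sequence adds at most $s-1$. So $H^i(\P(V),\G)=0$ for $i>n+2+s(\delta_E+1)+\sigma$, and Lemma \ref{bad} completes the proof.
\end{proof}

We also need a bound for Betti numbers. Describing squarefree polynomials by equations of low degree for this purpose follows \cite{GWX}, where the idea is credited to Sawin and Shusterman.

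\begin{lemma}\label{betti}
We have $\sum_i\dim H^i_c(V,\K)\le C^{\,n+|\mathcal P|}$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
We use Theorem 12 of \cite{K2} in the following form. Let $Y\subset\A^N$ be defined by $N'$ equations of degree $\le\Delta$, and let $g_1,g_2$ be polynomials of degree $\le\Delta$. Then $H_c^*(Y,\L_\psi(g_1)\otimes\L_\chi(g_2))$ has total dimension at most $C(\Delta)^{N+N'}$.

The cohomology sheaves of $\bigotimes_a\J(f(a))$ are made of $2^s$ constant sheaves on linear subspaces. So we may fix one such subspace and a summand $\bigotimes_j\wedge^{m_j}\F_j$. Let $\Phi$ be the monic polynomial with simple roots at $\mathcal P-\{\infty\}$. Take $f$ in the subspace with $F_j(f)=0$ on $R_j$, and impose for each $j$ the equations
$$D_jD_j^*=F_j(f),\qquad a_jD_j+b_j\Phi D_j'=1,\qquad D_j'v_j^2=u_jD_j+y_j.$$
Here $D_j$ is monic of degree $m_j$, the polynomials $b_j,v_j,y_j$ have degree $<m_j$, and $D_j^*,a_j,u_j$ have degree $O_d(n+|\mathcal P|)$.

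The first two equations say that $D_j$ is a squarefree divisor of $F_j(f)$ prime to $\Phi$. The polynomial $v_j$ is free, and the other unknowns are determined. By Lagrange interpolation, the coefficient of $T^{m_j-1}$ in $y_j$ is $\sum_{D_j(z)=0}v_j(z)^2$. Let $g_1$ be the sum of these coefficients over $j$.

The group $H_c^*(\A^1,\L_\psi(v^2))$ is one-dimensional and lies in degree $1$. So, by the K\"unneth formula, integrating $\L_\psi(g_1)$ over the $v_j$ gives a shift of the product of the sign local systems of the $D_j$. Its direct image with compact supports to $V^\circ$ is a shift of $\bigotimes_j\wedge^{m_j}\F_j$.

There are $O_d(n+|\mathcal P|)$ unknowns and equations, of degree at most $\max(d,3)$, so the quoted bound applies. It also applies over each of the at most $d$ points with $F(f)=0$, which we remove by excision.
\end{proof}

\section{Proof of the main theorems}

In this section $C$ denotes constants depending only on $d$. For ${\bf m}=(m_1,\dots,m_k)$ put
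$$S({\bf m})=\sum_{\substack{f\in\M_n\\F(f)\ne0}}\ \prod_{j=1}^k\ \sum_{\substack{D_j\mid F_j(f)\\\deg D_j=m_j}}\mu(D_j),\qquad
a({\bf m})=\sum_{\deg D_j=m_j}{\rm dens}({\bf D})\prod_{j=1}^k\mu(D_j).$$
Here ${\rm dens}({\bf D})$ is the proportion of residue classes $f$ modulo ${\rm lcm}(D_1,\dots,D_k)$ with $D_j\mid F_j(f)$ for all $j$.

\begin{proposition}\label{divisors}
Let $p$ and $n$ be large in terms of $d$ and $\eps$, and let $\deg h\le rn$. If $m_j\le d_jn$ for all $j$, then
$$|S({\bf m})-a({\bf m})q^n|\le q^{(\frac12+\eps)n+\frac w2}.$$
\end{proposition}

\begin{proof}
Since $\delta_E=o(E)$, we can fix $E>d+2$ with $(d+2)(\delta_E+2)/E<\eps/4$. Put $s=\lfloor(d+2)n/E\rfloor+1$ and $L=\lceil dn/s\rceil\le E$. For large $n$ we have $s\le n$ and $n+Ls\le(d+2)n<sE$. We can also choose $2L$ distinct primes of degree $s$ that do not divide $h$. Let $\mathfrak Q$ be their product.

Split both $S({\bf m})$ and $a({\bf m})$ according to the tuple $R_j=\gcd(D_j,\mathfrak Q)$. There are at most $2^{2Ed}$ tuples, and we fix one. Since $\sum m_j\le Ls$, there are $L$ prime factors $Q_1,\dots,Q_L$ of $\mathfrak Q$ that divide no $R_j$. For $0\le i\le L$ put
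$$n_i=n+is,\qquad h_i=h\,(Q_1\cdots Q_i)^r.$$
The number $w$ is the same for all the $h_i$. Let $F^{(i)}_j$ be the polynomials attached to $h_i$. Let $q^{n_i}A_i$ be the chosen piece of $S({\bf m})$, formed with $n_i$ and $h_i$. We write it as $\sum_{f\in\M_{n_i}}W_i(f)$.

We have $F_j^{(i)}(Q_if)=Q_i^{d_j}F_j^{(i-1)}(f)$, and the $D_j$ are prime to $Q_i$. Hence $W_i(Q_if)=W_{i-1}(f)$, and
\begin{equation}\label{difference}
q^{n_i}(A_i-A_{i-1})=\sum_{f\in\M_{n_i}}W_i(f)\,\big(1-q^s\,{\bf 1}_{Q_i\mid f}\big).
\end{equation}

Apply Section 4 to $n_i$ and $h_i$. We take for $\mathcal P$ the roots of $\mathfrak Q$ together with $\infty$, for $Q$ the roots of $Q_i$, and for the sets $R_j$ the roots of the polynomials $R_j$. The trace function of $\bigotimes_j\wedge^{m_j-\deg R_j}\F_j$ is $\pm W_i$, with a sign independent of $f$. The complex $\bigotimes_{a\in Q}\J(f(a))$ is the direct image of $\Ql$ from the locus of $f$ prime to $Q_i$. At a multiple of $Q_i$ its stalk is the cohomology of a torus whose $s$ coordinates are permuted cyclically by Frobenius. So its trace function is $1-q^s{\bf 1}_{Q_i\mid f}$. Averaging over the characters $\chi$ of $\Fq^\times$ selects the monic $f$ of degree $n_i$.

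Thus \eqref{difference} is, up to sign, an average of Frobenius traces on direct summands of $H_c^*(V,\K)$. The complex $\K$ has weights $\le s$, so by Deligne's theorem \cite{De} the group $H_c^\nu(V,\K)$ has weights $\le\nu+s$. Theorem \ref{vanishing} and Lemma \ref{betti} give
$$|A_i-A_{i-1}|\le C^n\,q^{\frac12\left(-n_i+w+s(\delta_E+2)+3(n_i+1)/p+3\right)}\le C^n\,q^{-\frac n2+\frac w2+\frac{\eps n}4}$$
for large $p$ and $n$.

It remains to compute $A_L$. Since $n_L\ge dn\ge\sum m_j$, the set $\M_{n_L}$ is equidistributed modulo ${\rm lcm}(D_j)$. The product $Q_1\cdots Q_L$ is invertible modulo this polynomial, so ${\rm dens}({\bf D})$ is the same for $h_L$ and $h$. Therefore $A_L$ equals the chosen piece of $a({\bf m})$, apart from the at most $d$ omitted polynomials with $F^{(L)}(f)=0$.

For such an $f$, exactly one $F^{(L)}_j(f)$ is zero. Its divisor sum is, up to sign, a coefficient of $(1-qu)(1-u^s)^{-2L}$, and the other divisor sums are at most $C^n$. So the omitted terms change $A_L$ by at most $C^nq^{1-n_L}$.

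We now sum over $i$ and over the tuples $(R_j)$. For large $p$ the factor $C^n$ is at most $q^{\eps n/4}$, and the proposition follows.
\end{proof}

\begin{lemma}\label{mainterm}
Let $q\ge16$, $p>d$ and $\deg h\le rn$. For every ${\bf m}$ and every index $j$,
$$|a({\bf m})|\le C^nq^d\,(q^{1/2}/2)^{-m_j}\prod_{i\ne j}2^{-m_i}.$$
If each $F_j$ is irreducible, then $\sum_{\bf m}a({\bf m})\prod_j(-m_j)=\mathfrak S$.
\end{lemma}

\begin{proof}
The series $Z({\bf u})=\sum a({\bf m}){\bf u}^{\bf m}$ is the product over $P$ of the factors
$$Z_P=\frac1{|P|}\sum_{f\bmod P}\ \prod_j\big(1-u_j^{\deg P}{\bf 1}_{P\mid F_j(f)}\big).$$
For $P\nmid h$ we have $Z_P=1-\sum_j\varrho_j(P)(u_j/q)^{\deg P}$, where $\varrho_j(P)$ counts the roots of $F_j$ modulo $P$.

Let $\zeta_j$ be the zeta function of the curve $\{F_j=0,\ h\ne0\}$. This curve is a tame \'etale cover of degree $d_j$ of $\{h\ne0\}\subset\A^1$, so its first Betti number is $O_d(n)$. By the Riemann hypothesis for curves, $\zeta_j(u/q)^{-1}$ is holomorphic and bounded by $C^nq^{d_j}$ on $|u|\le q^{1/2}/2$. Comparing Euler factors, we get
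$$Z({\bf u})=\prod_j\zeta_j(u_j/q)^{-1}\prod_{P\mid h}Z_P\prod_{P\nmid h}\Big(1+O_d\big(4^{-\deg P}|P|^{-1}\big)\Big)$$
on the polydisc $|u_j|\le q^{1/2}/2$. The last product converges and is bounded there. If all but one of the $|u_j|$ are at most $2$, then $|Z_P|\le C^{\deg P}$ for $P\mid h$. Cauchy's inequality gives the first assertion.

If $F_j$ is irreducible, then $\zeta_j(u/q)^{-1}$ vanishes at $u=1$. So $Z=Z^*\prod_j(1-u_j)$ with $Z^*$ holomorphic, and the required sum is $(-1)^k\partial_1\cdots\partial_kZ(1,\dots,1)=Z^*(1,\dots,1)$. For $|u_j|<1$ we have
$$Z^*=\prod_P\Big(Z_P\prod_j\big(1-u_j^{\deg P}/|P|\big)^{-1}\Big),$$
and $Z_P(1,\dots,1)=1-\varrho(P)/|P|$. The series $\sum_P(k-\varrho(P))/|P|$, ordered by degree, converges by the prime number theorem for the above curves. Abel's theorem now gives $Z^*(1,\dots,1)=\mathfrak S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
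For $g\ne0$ we have $\Lambda(g)=-\sum_{D\mid g}\mu(D)\deg D$. Since $\deg F_j(f)\le d_jn$, the sum in (a) equals
$$\sum_{m_j\le d_jn}S({\bf m})\prod_j(-m_j).$$
We apply Proposition \ref{divisors} with $\eps/2$ to each term. The number of terms and their coefficients are bounded by a polynomial in $n$. By Lemma \ref{mainterm}, extending the sum of the main terms to all ${\bf m}$ costs at most $C^nq^{d+n/2}$, and the extended sum is $\mathfrak S\,q^n$. For large $p$ and $n$ this proves (a).

In (b) we have $\deg F_j(f)=d_jn$, so $\mu(F_j(f))$ is the sum of $\mu(D)$ over the divisors $D$ of degree $d_jn$. Hence the sum in (b) is a combination, with polynomially bounded coefficients, of sums $S({\bf m})$ in which some $m_j\ge n$. For these, Lemma \ref{mainterm} gives $q^n|a({\bf m})|\le C^nq^{d+n/2}$, and Proposition \ref{divisors} finishes the proof.
\end{proof}

Theorem \ref{pairs} is the case $r=1$, $B_1=\{0\}$, $B_2=\{-1\}$ of Theorem \ref{general}(a).

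\end{document}
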